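\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\hop}{\operatorname{hop}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\title{Ultra-Sparse Exact Hopsets for Unweighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If a stretch of $1+\epsilon$ is allowed, undirected graphs have extremely sparse emulators and hopsets. Much less is known about what a few extra edges can achieve when no error is allowed. Folklore sampling gives exact hopsets with hopbound $\beta$ and $\tilde O(n^2/\beta^2)$ edges, and hence hopbound $\tilde O(\sqrt n)$ at linear size. This hopbound is optimal for weighted graphs \cite{BH23}.

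We show that every \emph{unweighted} graph, directed or undirected, has an exact hopset with $o(n)$ edges and hopbound $n^{4/9+o(1)}$. More generally, hopbound $\beta$ is achieved with
$\beta^{o(1)}\cdot\tilde O(n^2/\beta^{9/4}+n^{11/7}/\beta^{9/7})$
edges. This is polynomially better than sampling for every $\beta=n^c$ with $0<c<3/5$. For polynomially bounded integer weights, $o(n)$ edges give every pair at distance $d$ a shortest path with $n^{1/3+o(1)}d^{2/9}$ hops. The constructions are deterministic and run in polynomial time.

The main tool is an inequality for systems of shortest paths of integer length at most $L$. Up to a diagonal term, the triangle inequality is tight on an $\Omega(L^{-2/3})$ fraction of the triangles that these paths form.
\end{abstract}

\section{Introduction}

\subsection{Background and Our Results}

Let $G=(V,E)$ be an $n$-vertex graph with positive edge weights. Let $H$ be a set of additional edges, where $(u,v)\in H$ has weight $d_G(u,v)$. The set $H$ is a \emph{$(1+\epsilon,\beta)$-hopset} if all $u,v\in V$ satisfy
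\[
d^{(\beta)}_{G\cup H}(u,v)\le(1+\epsilon)\,d_G(u,v),
\]
where $d^{(\beta)}$ is the minimum length of a path with at most $\beta$ edges. The parameter $\beta$ is the \emph{hopbound}. When $\epsilon=0$, the hopset is called \emph{exact}.

For undirected graphs and constant $\epsilon>0$, hopsets of linear size and hopbound $n^{o(1)}$ are known \cite{Coh00,EN16,HP19}. The best constructions are essentially those of the near-additive emulators of Elkin and Peleg \cite{EP01} and of Thorup and Zwick \cite{TZ06}; see the survey \cite{EN20}. In PODC'21, Elkin and Matar \cite{EM21} showed that near-additive emulators of unweighted graphs can be \emph{ultra-sparse}, with only $o(n)$ more edges than a tree. All these results depend on the slack $\epsilon$, and $\beta$ must grow rapidly as $\epsilon$ decreases \cite{ABP18}. This raises the question of what $o(n)$ extra edges can do for an unweighted graph when there is no slack at all. Exact emulators cannot be sparse in general, so this is a question about hopsets.

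The standard exact hopset goes back to Ullman and Yannakakis \cite{UY91}. One samples $\tilde O(n/\beta)$ vertices and joins every two of them. This uses $\tilde O(n^2/\beta^2)$ edges, so linear size corresponds to $\beta=\tilde O(\sqrt n)$. In SODA'22, Kogan and Parter \cite{KP22a} improved on sampling for directed reachability, where $\tilde O(n^2/\beta^3+(n/\beta)^{3/2})$ edges suffice. Bernstein and Wein \cite{BW23} obtained the corresponding hopbound $\tilde O(n^{1/3})$ for directed $(1+\epsilon,\beta)$-hopsets of linear size, for constant $\epsilon$.

In FOCS'23, Bodwin and Hoppenworth \cite{BH23} proved that no such improvement exists for exact hopsets: some weighted graphs require hopbound $\tilde\Omega(\sqrt n)$ at linear size. Their graphs rely on finely tuned weights. The lower bounds for unweighted graphs are much weaker, e.g., $\Omega(n^{2/7})$ in \cite{HXX25}. We know of no published hopbound polynomially below $\sqrt n$ for such graphs, even undirected ones.

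In this paper we show that every unweighted graph, directed or undirected, has an exact hopset with $o(n)$ edges and hopbound
\[
\beta=n^{4/9+o(1)}.
\]
This is one point on a tradeoff. For every $\beta\ge 3$ and every graph with integer weights in $[1,W]$, we construct an exact hopset with hopbound $\beta$ and
\[
\beta^{o(1)}\cdot O\!\left(\left(\frac{W^{1/2}n^2}{\beta^{9/4}}+\frac{W^{2/7}n^{11/7}}{\beta^{9/7}}\right)\log^2 n\right)
\]
edges. For $W=1$ this is polynomially smaller than $n^2/\beta^2$ whenever $\beta=n^c$ and $0<c<3/5$. Combined with \cite{BH23}, it separates weighted from unweighted graphs by a factor of $n^{1/18-o(1)}$ in the hopbound.

These bounds follow from a distance-sensitive result. At every size, pairs at distance at most $L$ can be served exactly with a hopbound that exceeds the reachability bound of \cite{KP22a} by a factor of only $L^{2/9+o(1)}$, up to logarithms. We do not claim that the exponents $2/9$ and $4/9$ are optimal.

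\subsection{Technical Overview}

The algorithm is greedy. It keeps a shortest path with the fewest hops for each pair that still needs more than $\beta$ hops. It then adds a set of edges that saves many hops per edge. This set is either a single edge or a star. The difficulty is to show that a good set always exists.

Consider three vertices $x,y,z$ such that each of the pairs $(x,y)$, $(y,z)$, $(x,z)$ lies on one of the paths. Call this a \emph{triangle}, with \emph{excess} $d(x,y)+d(y,z)-d(x,z)$. If the excess is zero, the triangle is \emph{flat}, and the path through $x$ and $z$ can be rerouted through $y$ at no cost. Many flat triangles therefore yield a good star.

A spectral argument shows that there are many triangles. If distances are integers bounded by $L$, the excess takes $O(L)$ values, so one might hope that a $1/L$ fraction of the triangles are flat. At linear size this would give $\beta^3\approx nL$. Sampling handles distances above $\sqrt n$, so we would obtain $\beta\approx\sqrt n$ once again. To make progress, we must show that zero is polynomially more frequent than a typical value of the excess.

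To this end, let $\Psi(\zeta)$ be the Fourier transform of the distribution of the excess. The triangle inequality says that $\Psi$ has no negative frequencies. We also show, using positive semidefiniteness, that $2\re\Psi\ge|\Psi|$, apart from terms that we can control. Thus $\Psi$ is analytic in the upper half-plane and takes its values in the sector $|\arg z|\le\pi/3$. Such a function cannot decay faster than $\zeta^{-2/3}$. This makes an $\Omega(L^{-2/3})$ fraction of the triangles flat, and leads to $\beta^3\approx nL^{2/3}$. For $L=\sqrt n$ we get $\beta\approx n^{4/9}$.

\subsection{Related Work}

Greedy minimization of the total number of hops was used for transitive-closure spanners by Berman, Raskhodnikova and Ruan \cite{BRR10}, and for hopsets by Bals et al.\ \cite{BBB25}. We use the same type of potential. Adding a star in each step is in the spirit of the two-hop covers of Cohen et al.\ \cite{CHKZ03}. Counting triangles by traces of positive semidefinite matrices, and testing a positivity condition against a Fej\'er-type kernel, are classical methods. The new ingredient is Theorem~\ref{thm:flat}.

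Integrality of distances has been exploited for the distance preservers of Coppersmith and Elkin \cite{CE06}, in \cite{BV21} and recently in \cite{CCTY26,GP26}. Those arguments bound the number of steps at which one shortest path fails to move away from the source of another. General reductions between hopsets and emulators appear in \cite{KP22b,AFG26}. Our proofs do not rely on any of these results.

\subsection{Outline}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:bounded} constructs hopsets for pairs at bounded distance, and its result is stated in Corollary~\ref{cor:bounded}. Section~\ref{sec:all} treats all pairs. The final bounds are Corollaries~\ref{cor:tradeoff}, \ref{cor:ultra} and~\ref{cor:sensitive}.

\subsection{Preliminaries}\label{sec:prelim}

From now on $G$ is directed, has $n\ge2$ vertices, and has positive integer weights. An undirected graph is handled by replacing each edge with two opposite arcs and ignoring the directions of the hopset edges.

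We write $d$ for $d_G$. Hopset edges never change distances. For a pair at finite distance, $\hop_H(s,t)$ is the smallest number of edges on a shortest $s$--$t$ path in $G\cup H$. The logarithm $\log$ has base $2$, and $\ii$ is the imaginary unit. For a matrix $X$, its conjugate transpose is $X^*$ and its Frobenius norm is $\|X\|_F$.

\section{A Construction for Bounded Distances}\label{sec:bounded}

Fix integers $L\ge2$ and $\beta\ge1$. In this section we construct a set $H$ such that $\hop_H(s,t)\le\beta$ whenever $d(s,t)\le L$. Section~\ref{sec:construction} describes the algorithm, and Section~\ref{sec:analysis} analyzes it.

\subsection{The Construction}\label{sec:construction}

The algorithm starts with $H=\emptyset$. A pair $(s,t)$ is \emph{active} if $d(s,t)\le L$ and $\hop_H(s,t)>\beta$. Define
\[
\Phi=\sum_{(s,t)\text{ active}}\hop_H(s,t).
\]
As long as there is an active pair, the algorithm performs an iteration that adds edges to $H$ and decreases $\Phi$.

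\subsubsection{Setting Parameters}

Set
\[
B=2^{\lceil\sqrt{\log L}\,\rceil},\qquad J=\lfloor\log_BL\rfloor+1,\qquad K=(\lfloor\log L\rfloor+1)^J,\qquad Q=10^{10}K^3J^2B^2 .
\]
All four quantities are $L^{o(1)}$. A distance has \emph{scale} $j$ if it lies in $[B^j,B^{j+1})$. Every distance between $1$ and $L$ has a scale in $\{0,\dots,J-1\}$. Let
\[
\xi=\frac{\beta^3}{Q\,n\,L^{2/3}},
\]
and let $\lambda$ be the largest number of the form $2^a$, $a\in\mathbb Z$, that is at most $\min\{\xi,\sqrt\xi\}$.

If $\xi<1/n$, the algorithm simply joins all pairs at finite distance. This uses at most $n^2\le n/\xi$ edges. We therefore assume that $\xi\ge1/n$. Then $\beta^3\ge Q$, and
\begin{equation}\label{eq:params}
\beta\ge6K,\qquad \lambda\ge\frac1{2n},\qquad \lambda+\lambda^2\le2\xi .
\end{equation}

\subsubsection{Execution Details}

An iteration consists of three tasks.

\paragraph{Task 1: Marking.}
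Different paths may cover the same distance with very different numbers of hops. This task selects positions at which all the paths look alike.

For each active pair, fix a shortest path $(v_0,\dots,v_h)$ in $G\cup H$ with the fewest edges, and call it a \emph{route}. A position $a\in\{0,\dots,h\}$ on a route is a \emph{candidate} if $a$ is divisible by $3$. For a candidate $a$ and a scale $j$, let
\[
f_j=\bigl|\{b: a\le b\le h,\ d(v_a,v_b)<B^j\}\bigr| .
\]
The \emph{type} of the candidate is the vector $(\lfloor\log f_j\rfloor)_{0\le j<J}$. Since $1\le f_j\le B^j\le L$, there are at most $K$ types.

Choose the most frequent type over all routes, and call its candidates \emph{marks}. Let $\Delta$ be the total number of marks. Let $N_0,\dots,N_{J-1}$ be the powers of two for which every mark satisfies $N_j\le f_j<2N_j$. Finally, set $\tau=\lambda\Delta$.

\paragraph{Task 2: Forming lines and nodes.}
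This task splits vertices that carry many marks. Take $n$ copies of every route, and call the copies \emph{lines}. Together they carry $n\Delta$ marks. For each vertex, partition the marks located at it into groups of size $\Delta$ and at most one smaller group. The groups are called \emph{nodes}. There are at most $n\Delta/\Delta+n=2n$ nodes.

A node \emph{lies on} a line if it contains a mark of that line. Thus every node lies on at most $\Delta$ lines. Distances and edges between nodes refer to their underlying vertices. For nodes $x,y$, let
\[
A(x,y)=\text{the number of lines on which both $x$ and $y$ lie, with $x$ strictly before $y$.}
\]
If $A(x,y)>0$, then $1\le d(x,y)\le L$.

\paragraph{Task 3: Adding edges.}
Call a pair of nodes $(x,y)$ \emph{popular} if $d(x,y)$ has scale $j$ and $A(x,y)\ge2\tau/N_j$, for some $j<J$. If a popular pair exists, the algorithm adds the edge $(x,y)$ to $H$, and the iteration ends.

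Otherwise it adds a star, chosen as follows. For a node $y$, let $In_j(y)$ be the set of nodes $x$ such that $A(x,y)>0$ and $d(x,y)$ has scale $j$. Let $Out_j(y)$ be the set of nodes $z$ such that $A(y,z)>0$ and $d(y,z)$ has scale $j$. Let $\pi$ be a line from $s$ to $t$. If $d(s,y)+d(y,t)=d(s,t)$, put
\begin{align*}
X_j(\pi,y)&=\{x\in In_j(y):\ x\text{ lies on }\pi,\ d(s,x)+d(x,y)=d(s,y)\},\\
Z_j(\pi,y)&=\{z\in Out_j(y):\ z\text{ lies on }\pi,\ d(y,z)+d(z,t)=d(y,t)\}.
\end{align*}
If not, both sets are empty. Note that $y$ need not lie on $\pi$. Define
\[
\alpha_j(\pi,y)=\sum_{x\in X_j(\pi,y)}A(x,y),\qquad
\omega_j(\pi,y)=\sum_{z\in Z_j(\pi,y)}A(y,z),
\]
\[
T(y,j,j')=\sum_\pi\alpha_j(\pi,y)\,\omega_{j'}(\pi,y).
\]
The algorithm finds a node $y$ and scales $j,j'$ with
\begin{equation}\label{eq:center}
T(y,j,j')\ge600B^2\Delta\tau^2 .
\end{equation}
Lemma~\ref{lem:exists} shows that they exist. It then adds to $H$ the star centered at $y$ that is given by Lemma~\ref{lem:star}. This completes the iteration.

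\subsection{Analysis of the Construction}\label{sec:analysis}

Section~\ref{sec:flat} proves that many triangles are flat. Section~\ref{sec:iteration} deduces that every iteration makes progress. The size and the running time are bounded in Sections~\ref{sec:size} and~\ref{sec:time}.

\subsubsection{Counting Flat Triangles}\label{sec:flat}

We use only two facts here: lines are shortest paths with integer distances bounded by $L$, and each node lies on at most $\Delta$ lines. Let $m$ be the number of nodes, and define
\[
\sigma=\frac2m\sum_{x,y}A(x,y),\qquad \mathcal E=\Delta\sum_{x,y}A(x,y)^2 .
\]
For an integer $r$, define the following sums over ordered triples of nodes:
\begin{align*}
T_r&=\sum_{d(x,y)+d(y,z)-d(x,z)=r}A(x,y)A(y,z)A(x,z),\\
U_r&=\sum_{d(x,y)+d(y,z)+d(z,x)=r}A(x,y)A(y,z)A(z,x).
\end{align*}
So $T_r$ counts triangles of excess $r$, and $U_r$ counts cyclically oriented triples of perimeter $r$. By the triangle inequality, $T_r=0$ unless $0\le r\le2L$. Also, $U_r=0$ unless $1\le r\le3L$. For real $\zeta$, let
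\[
\Psi(\zeta)=\sum_rT_re^{\ii\zeta r},\qquad\Theta(\zeta)=\sum_rU_re^{\ii\zeta r},
\]
and for a complex number $c$ with $|c|=1$, let
\[
F_c(\zeta)=2\re\Psi(\zeta)-\re\bigl(\bar c\,(\Psi(\zeta)+\Theta(\zeta))\bigr)+2\mathcal E .
\]

\begin{lemma}\label{lem:psd}
For every real $\zeta$ and every $c$ with $|c|=1$, we have $F_c(\zeta)\ge0$. Moreover, $F_{-1}(0)\ge\sigma^3/2$.
\end{lemma}

\begin{proof}
Let $Y$ be the $m\times m$ matrix with entries $Y_{xy}=A(x,y)e^{\ii\zeta d(x,y)}$, where $Y_{xy}=0$ if $A(x,y)=0$. Then
\[
\tr(Y^2Y^*)=\Psi(\zeta),\qquad\tr(Y^3)=\Theta(\zeta).
\]
For a line $\pi$ that starts at $s$, let $u_\pi$ be the vector with $u_\pi(x)=e^{-\ii\zeta d(s,x)}$ if $x$ lies on $\pi$, and $u_\pi(x)=0$ otherwise. If $x$ precedes $y$ on $\pi$, then $d(s,y)-d(s,x)=d(x,y)$. Hence
\[
M:=\sum_\pi u_\pi u_\pi^*=D+S,
\]
where $S=Y+Y^*$, and $D$ is diagonal with entries in $[0,\Delta]$. The matrix $M$ is positive semidefinite.

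Let $X=Y-cY^*$. By cyclicity of the trace,
\[
\tr(Y^*SY)=\tr(YSY^*)=2\re\Psi,\qquad\tr(YSY)=\Psi+\Theta ,
\]
and $\tr(Y^*SY^*)$ is the complex conjugate of $\tr(YSY)$. Therefore
\[
\tr(X^*SX)=4\re\Psi-2\re\bigl(\bar c(\Psi+\Theta)\bigr).
\]
In addition, $\tr(X^*DX)\le\Delta\|X\|_F^2\le4\Delta\|Y\|_F^2=4\mathcal E$. Adding the two gives
\[
2F_c(\zeta)\ge\tr(X^*MX)\ge0 .
\]

Now take $\zeta=0$ and $c=-1$, so that $X=S$ is real and symmetric. Let $\sigma_1$ be its largest eigenvalue, with unit eigenvector $v$. The Rayleigh quotient of the all-ones vector is $\sigma$, so $\sigma_1\ge\sigma\ge0$. Since $SMS$ and $D$ are positive semidefinite,
\[
\tr(SMS)\ge v^*SMSv=\sigma_1^2\,v^*(D+S)v\ge\sigma_1^3\ge\sigma^3 .\qedhere
\]
\end{proof}

We will integrate $F_c$ against a weight that cancels all triangles of positive excess. For $\zeta>0$ and an integer $r\ge0$, let
\[
w(\zeta)=\zeta^{-1/3}\cdot\frac{2(1-\cos\zeta)}{\zeta^2}\ \ge 0,\qquad
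\widehat w(r)=\int_0^\infty w(\zeta)e^{\ii\zeta r}\,d\zeta .
\]

\begin{lemma}\label{lem:weight}
The weight $w$ has the following properties.
\begin{enumerate}
\item $\widehat w(0)\le4$.
\item $\int_0^aw(\zeta)\,d\zeta\ge a^{2/3}$ for every $0<a\le1$.
\item For every $r\ge1$, we have $\widehat w(r)=e^{\ii\pi/3}\rho_r$ for some real $\rho_r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $2(1-\cos\zeta)/\zeta^2\le\min\{1,4/\zeta^2\}$. Splitting the integral at $\zeta=2$ gives $\widehat w(0)\le\frac32\cdot2^{2/3}+3\cdot2^{-4/3}<4$. On $(0,1]$ we have $2(1-\cos\zeta)/\zeta^2\ge1-\zeta^2/12\ge2/3$, which gives the second property.

For the third, extend $w(\zeta)e^{\ii\zeta r}$ analytically to the first quadrant, using the principal branch of $\zeta^{-1/3}$. Since $r\ge1$, throughout this quadrant
\[
\bigl|2(1-\cos\zeta)e^{\ii\zeta r}\bigr|=\bigl|2e^{\ii\zeta r}-e^{\ii\zeta(r+1)}-e^{\ii\zeta(r-1)}\bigr|\le4 .
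\]
So the integrand is $O(|\zeta|^{-7/3})$ at infinity and $O(|\zeta|^{-1/3})$ at zero. By Cauchy's theorem we may move the integral to the ray $\zeta=\ii u$, $u>0$. This yields
\[
\widehat w(r)=e^{\ii\pi/3}\int_0^\infty u^{-1/3}\,\frac{2(\cosh u-1)}{u^2}\,e^{-ru}\,du ,
\]
and the last integral is finite and positive.
\end{proof}

\begin{theorem}\label{thm:flat}
Let $T=\sum_rT_r$. Then $T+\mathcal E\le112\,L^{2/3}(T_0+\mathcal E)$, and
\[
\sigma^3\le900\,L^{2/3}\,(T_0+\mathcal E).
\]
\end{theorem}

\begin{proof}
Let $U=\sum_rU_r$. The inequality $F_1(0)\ge0$ reads
\begin{equation}\label{eq:U}
U\le T+2\mathcal E .
\end{equation}
By Lemma~\ref{lem:psd} and \eqref{eq:U},
\begin{equation}\label{eq:sigma}
\sigma^3\le2F_{-1}(0)=2(3T+U+2\mathcal E)\le8(T+\mathcal E).
\end{equation}

Now fix $c=e^{\ii\pi/3}$ and write $F=F_c$. We bound $I=\int_0^\infty w(\zeta)F(\zeta)\,d\zeta$ from both sides.

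For the upper bound, expand $F$ and apply Lemma~\ref{lem:weight}. For $r\ge1$, the coefficient of $T_r$ in $I$ is
\[
2\re\widehat w(r)-\re\bigl(\bar c\,\widehat w(r)\bigr)=\bigl(2\cos(\pi/3)-1\bigr)\rho_r=0 ,
\]
and the coefficient of $U_r$ is $-\rho_r<0$. Recall that $U_0=0$. Therefore
\[
I\le\widehat w(0)\left(\tfrac32T_0+2\mathcal E\right)\le8(T_0+\mathcal E).
\]

For the lower bound, \eqref{eq:U} gives
\[
F(0)=\tfrac32T-\tfrac12U+2\mathcal E\ge T+\mathcal E ,
\qquad
|F'(\zeta)|\le6LT+3LU\le9L(T+\mathcal E).
\]
Hence $F\ge(T+\mathcal E)/2$ on $[0,1/(18L)]$. Elsewhere $F\ge0$, by Lemma~\ref{lem:psd}. So, by Lemma~\ref{lem:weight},
\[
I\ge\frac{T+\mathcal E}{2\,(18L)^{2/3}}\ge\frac{T+\mathcal E}{14\,L^{2/3}} .
\]
The two bounds give the first claim, and \eqref{eq:sigma} then gives the second.
\end{proof}

\subsubsection{Analysis of a Single Iteration}\label{sec:iteration}

We first record what the marking achieves.

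\begin{lemma}\label{lem:marks}
We have $\Delta\ge\Phi/(3K)$. In addition, the following hold for every scale $j$ and every line, where $s$ denotes the first vertex of the line.
\begin{enumerate}
\item Any set of $B^{j+1}$ consecutive integers contains $d(s,x)$ for at most $2BN_j$ marks $x$ of the line.
\item If marks $x,z$ appear in this order on the line and $d(x,z)\ge B^j$, then the line has at least $\max\{3,N_j\}$ edges between them.
\end{enumerate}
\end{lemma}

\begin{proof}
A route with $h$ edges has at least $h/3$ candidates, and there are at most $K$ types. Hence $\Delta\ge\Phi/(3K)$.

Split the $B^{j+1}$ integers into $B$ blocks of $B^j$ consecutive integers. All the marks of a block are counted by the value $f_j$ of its first mark, and $f_j<2N_j$. This proves the first item.

For the second, the $f_j\ge N_j$ consecutive positions that begin at $x$ are at distance less than $B^j$ from $x$, so $z$ comes after all of them. Also, the positions of marks are divisible by $3$.
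\end{proof}

Every node lies on at most $\Delta$ lines, so the first item implies
\begin{equation}\label{eq:degree}
\sum_{x\in In_j(y)}A(x,y)\le2BN_j\Delta,\qquad\sum_{z\in Out_j(y)}A(y,z)\le2BN_j\Delta .
\end{equation}
For $x\in X_j(\pi,y)$ we have $d(s,x)=d(s,y)-d(x,y)$, and for $z\in Z_j(\pi,y)$ we have $d(s,z)=d(s,y)+d(y,z)$. By the same item, each of these two sets has at most $2BN_j$ elements. Consequently, \emph{if there is no popular pair}, then
\begin{equation}\label{eq:alpha}
\alpha_j(\pi,y)\le4B\tau,\qquad\omega_j(\pi,y)\le4B\tau .
\end{equation}

The \emph{gain} of a set $H'$ of edges is the sum of $\hop_H(s,t)-\hop_{H\cup H'}(s,t)$ over all lines, where $s,t$ are the endpoints of the line. We call $H'$ \emph{good} if it is nonempty and its gain is at least $\tau|H'|$.

\begin{lemma}\label{lem:edge}
If $(x,y)$ is popular, then the set consisting of the edge $(x,y)$ is good.
\end{lemma}

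\begin{proof}
Let $j$ be the scale of $d(x,y)$. By Lemma~\ref{lem:marks}, each of the $A(x,y)\ge2\tau/N_j$ lines through $x$ and $y$ saves at least $\max\{3,N_j\}-1\ge N_j/2$ hops.
\end{proof}

\begin{lemma}\label{lem:star}
Suppose that there is no popular pair and that $y,j,j'$ satisfy \eqref{eq:center}. Then there is a good set of edges incident to $y$, and it can be found in deterministic polynomial time.
\end{lemma}

\begin{proof}
Let $N=\max\{N_j,N_{j'}\}$ and $k=\lceil N\Delta/\tau\rceil$. Draw $k$ nodes $x$ from $In_j(y)$, with probabilities proportional to $A(x,y)$. Draw $k$ nodes $z$ from $Out_{j'}(y)$, with probabilities proportional to $A(y,z)$. All draws are independent, and both sets are nonempty by \eqref{eq:center}. Let $H'$ consist of the resulting edges $(x,y)$ and $(y,z)$, so $1\le|H'|\le2k$.

Say that a line $\pi$ from $s$ to $t$ is \emph{served} if some $x\in X_j(\pi,y)$ is among the first $k$ draws and some $z\in Z_{j'}(\pi,y)$ is among the last $k$. In this case
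\[
d(s,x)+d(x,y)+d(y,z)+d(z,t)=d(s,t).
\]
Thus $x$ precedes $z$ on $\pi$, and $d(x,z)=d(x,y)+d(y,z)\ge\max\{B^j,B^{j'}\}$. By Lemma~\ref{lem:marks}, the line has at least $\max\{3,N\}$ edges between $x$ and $z$. Replacing them by $(x,y)$ and $(y,z)$ gives a shortest path and saves at least $\max\{3,N\}-2\ge N/3$ hops.

Fix $\pi$, and let $\theta=k\,\alpha_j(\pi,y)/(2BN\Delta)$. By \eqref{eq:degree}, the first $k$ draws hit $X_j(\pi,y)$ with probability at least $1-e^{-\theta}$. If $k=1$, then $\theta\le1$ by \eqref{eq:degree}. If $k\ge2$, then $k\le2N\Delta/\tau$, and so $\theta\le4$ by \eqref{eq:alpha}. In both cases $1-e^{-\theta}\ge\theta/5$. The same estimate applies to $Z_{j'}(\pi,y)$. Hence the expected number of served lines is at least
\[
\frac{k^2}{100B^2N^2\Delta^2}\,T(y,j,j')\ \ge\ \frac{6k^2\tau^2}{N^2\Delta}\ \ge\ \frac{6k\tau}{N},
\]
where we used \eqref{eq:center} and then $k\ge N\Delta/\tau$. An outcome that serves this many lines has gain at least $2k\tau\ge\tau|H'|$.

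Since $N\le n$, \eqref{eq:params} gives $k=\lceil N/\lambda\rceil\le2n^2$. Conditioned on any prefix of the draws, the probability that a given line is served is a product of two explicit rational numbers. The method of conditional expectations therefore finds a good outcome in polynomial time.
\end{proof}

It remains to show that Task 3 never gets stuck.

\begin{lemma}\label{lem:exists}
If there is no popular pair, then some $y,j,j'$ satisfy \eqref{eq:center}.
\end{lemma}

\begin{proof}
Suppose not. We bound the three quantities $T_0$, $\mathcal E$ and $\sigma$ of Theorem~\ref{thm:flat}.

Consider a triple $x,y,z$ that contributes to $T_0$, and a line $\pi$ from $s$ to $t$ that is counted by $A(x,z)$. Then $d(s,x)+d(x,y)+d(y,z)+d(z,t)=d(s,t)$. So $x\in X_j(\pi,y)$ and $z\in Z_{j'}(\pi,y)$, where $j$ and $j'$ are the scales of $d(x,y)$ and $d(y,z)$. Hence
\[
T_0\le\sum_{y,j,j'}T(y,j,j')\le2n\cdot J^2\cdot600B^2\Delta\tau^2 .
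\]
Since no pair is popular, \eqref{eq:degree} gives
\[
\mathcal E\le\Delta\sum_y\sum_j\frac{2\tau}{N_j}\cdot2BN_j\Delta\le8nJB\Delta^2\tau .
\]
As $\tau=\lambda\Delta$, these two bounds and \eqref{eq:params} yield
\[
T_0+\mathcal E\le1200\,nJ^2B^2\Delta^3(\lambda^2+\lambda)\le2400\,nJ^2B^2\Delta^3\xi .
\]

Let $q_\pi$ be the number of marks on the line $\pi$, and let $\bar q$ be its average over all lines. There are at most $\Phi/\beta$ routes. So $\bar q\ge\Delta\beta/\Phi\ge\beta/(3K)\ge2$, by Lemma~\ref{lem:marks} and \eqref{eq:params}. Using $\sum_\pi q_\pi=n\Delta$, $m\le2n$ and convexity, we get
\[
\sigma=\frac1m\sum_\pi q_\pi(q_\pi-1)\ge\frac{n\Delta(\bar q-1)}{2n}\ge\frac{\Delta\beta}{12K}.
\]
Theorem~\ref{thm:flat} now implies
\[
\beta^3\le12^3\cdot900\cdot2400\cdot K^3J^2B^2\,nL^{2/3}\xi<Q\,nL^{2/3}\xi=\beta^3,
\]
a contradiction.
\end{proof}

\subsubsection{Analysis of the Number of Edges}\label{sec:size}

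\begin{lemma}\label{lem:size}
The algorithm stops after at most $n^3$ iterations, and
\[
|H|=O(K\log n)\cdot\left(\frac n\xi+\frac n{\sqrt\xi}\right).
\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:edge}--\ref{lem:exists}, every iteration adds a good set $H'$. Each active pair has $n$ lines, and an inactive pair never becomes active. So $\Phi$ decreases by at least
\[
\frac{\tau|H'|}{n}=\frac{\lambda\Delta|H'|}{n}\ge\frac{|H'|}{R}\,\Phi,\qquad\text{where }R=\frac{3Kn}{\lambda}.
\]
In particular, $|H'|\le R$, and $\Phi$ is multiplied by at most $e^{-|H'|/R}$. The potential is an integer that starts below $n^3$ and strictly decreases, which bounds the number of iterations. It is at least $1$ before the last iteration, so all the earlier iterations add at most $3R\ln n$ edges in total. Thus $|H|\le R(3\ln n+1)$. Finally, $1/\lambda\le2(1/\xi+1/\sqrt\xi)$.
\end{proof}

\subsubsection{Analysis of the Hopbound and the Running Time}\label{sec:time}

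When the algorithm stops, no pair is active. So $\hop_H(s,t)\le\beta$ whenever $d(s,t)\le L$.

Routes are found by minimizing the pair (length, number of edges) lexicographically. An iteration has at most $n^3$ lines and $2n$ nodes, so all the quantities in Task 3 can be computed directly from their definitions. Together with Lemmas~\ref{lem:star} and~\ref{lem:size}, this shows that the running time is polynomial. Substituting the value of $\xi$ into Lemma~\ref{lem:size} gives the following result, which also covers the case $\xi<1/n$.

\begin{corollary}\label{cor:bounded}
Let $G$ be an $n$-vertex graph with positive integer weights, and let $L\ge2$ and $\beta\ge1$ be integers. One can compute, in deterministic polynomial time, a set $H$ of
\[
L^{o(1)}\cdot O\!\left(\left(\frac{n^2L^{2/3}}{\beta^3}+\frac{n^{3/2}L^{1/3}}{\beta^{3/2}}\right)\log n\right)
\]
edges such that $\hop_H(s,t)\le\beta$ for every pair with $d(s,t)\le L$.
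\end{corollary}

\section{Hopsets for All Distances}\label{sec:all}

To handle all pairs, we combine Corollary~\ref{cor:bounded} with the folklore construction, which is now needed only for paths with many vertices.

Suppose that the weights are integers in $[1,W]$. Let $\beta\ge3$ and $\ell\ge1$ be integers. Fix a shortest path in $G$ for each pair at finite distance. For each of these paths that has at least $2\ell$ vertices, consider its first $\ell$ vertices and its last $\ell$ vertices. The greedy hitting-set algorithm finds a set $C$ of $O((n/\ell)\log n)$ vertices that meets all these sets. Let $H_1$ join every ordered pair of vertices of $C$ at finite distance. Let $H_2$ be given by Corollary~\ref{cor:bounded}, with $L=2\ell W$ and hopbound $\beta'=\lfloor(\beta-1)/2\rfloor$.

\begin{lemma}\label{lem:combine}
The set $H_1\cup H_2$ is an exact hopset with hopbound $\beta$.
\end{lemma}

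\begin{proof}
If the fixed $s$--$t$ path has fewer than $2\ell$ vertices, then $d(s,t)\le L$, and $\beta'$ hops suffice. Otherwise, take $u\in C$ among its first $\ell$ vertices and $v\in C$ among its last $\ell$ vertices. Both $d(s,u)$ and $d(v,t)$ are at most $L$, and $(u,v)\in H_1$. This gives a shortest path with at most $2\beta'+1\le\beta$ edges.
\end{proof}

We now choose $\ell$. Let
\[
\ell_0=\min\left\{\beta^{9/8}W^{-1/4},\ n^{3/14}\beta^{9/14}W^{-1/7}\right\},\qquad
p=\frac{W^{1/2}n^2}{\beta^{9/4}}+\frac{W^{2/7}n^{11/7}}{\beta^{9/7}} .
\]
Then $(n/\ell_0)^2\le p$. If $\ell_0<1$, then $p>n^2$, and we can afford to join all pairs. Otherwise set $\ell=\lceil\ell_0\rceil$, so that $|H_1|=O(p\log^2n)$. Since $L\le4\ell_0W$, the two terms in the definition of $\ell_0$ give, respectively,
\[
\frac{n^2L^{2/3}}{\beta^3}=O\!\left(\frac{W^{1/2}n^2}{\beta^{9/4}}\right),\qquad
\frac{n^{3/2}L^{1/3}}{\beta^{3/2}}=O\!\left(\frac{W^{2/7}n^{11/7}}{\beta^{9/7}}\right).
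\]
Moreover, $\ell_0\ge1$ implies $W\le\beta^{9/2}$, and so $L\le4\beta^{9/2}$. Hence the factor $L^{o(1)}$ is $\beta^{o(1)}$. As $\beta'=\Omega(\beta)$, we obtain the general tradeoff.

\begin{corollary}\label{cor:tradeoff}
For every integer $\beta\ge3$, every directed or undirected $n$-vertex graph with integer weights in $[1,W]$ has an exact hopset with hopbound $\beta$ and
\[
\beta^{o(1)}\cdot O\!\left(\left(\frac{W^{1/2}n^2}{\beta^{9/4}}+\frac{W^{2/7}n^{11/7}}{\beta^{9/7}}\right)\log^2n\right)
\]
edges. It can be computed in deterministic polynomial time.
\end{corollary}

For $W=1$ and $\beta=\lceil g\cdot n^{4/9}\rceil\le n$ with $g\ge1$, this size is at most $n^{1+o(1)}/g^{9/7}$. A suitable choice of $g=n^{o(1)}$ makes it $o(n)$.

\begin{corollary}\label{cor:ultra}
Every directed or undirected unweighted $n$-vertex graph has an exact hopset with $o(n)$ edges and hopbound $n^{4/9+o(1)}$. It can be computed in deterministic polynomial time.
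\end{corollary}

Finally, suppose that the weights are polynomially bounded. Apply Corollary~\ref{cor:bounded} to each of the $O(\log n)$ values $L=2,4,8,\dots$, up to the first one that is at least $nW$, with $\beta=\lceil g\cdot n^{1/3}L^{2/9}\rceil$. The union of the resulting sets has at most $n^{1+o(1)}/g^{3/2}$ edges, and again we take a suitable $g=n^{o(1)}$.

\begin{corollary}\label{cor:sensitive}
Every directed or undirected $n$-vertex graph with polynomially bounded positive integer weights has a set $H$ of $o(n)$ hopset edges such that
\[
\hop_H(s,t)\le n^{1/3+o(1)}\cdot d(s,t)^{2/9}
\]
for every pair $s,t$ at finite distance. It can be computed in deterministic polynomial time.
\end{corollary}

\end{document}
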